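# The Kostant–Sekiguchi homeomorphism in all types and for all eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a classical Lie algebra, Chen and Nadler constructed an equivariant homeomorphism between the elements with real eigenvalues in a real form $\mathfrak g_{\mathbb R}$ and those in the corresponding symmetric subspace $\mathfrak p$. They conjectured the same for the exceptional types. We prove this conjecture by an argument uniform in the type, and strengthen the result in two ways. The homeomorphism can be taken semialgebraic. It also extends to all of $\mathfrak g_{\mathbb R}$, once elements of $\mathfrak p$ are allowed to carry a parabolic weight. These results follow from a description of the space of all bounded solutions of Nahm's equations on a half-line.

## 1. Introduction

### 1.1. Notation

Let $G$ be a connected complex reductive group, $\delta$ a compact conjugation, and $U=G^\delta$. Fix an embedding $G\subset GL_n(\mathbb C)$ with $\delta(g)=(g^*)^{-1}$. Let $\mathfrak m$ be the space of Hermitian matrices in $\mathfrak g$, and let $\chi:\mathfrak g\to\mathfrak g/\!/G$ be the adjoint quotient. Let $\mathfrak g^{\rm re}\subset\mathfrak g$ be the set of matrices with real eigenvalues. We use the inner product $\langle a,b\rangle=\operatorname{Re}\operatorname{tr}(ab^*)$ and its norm.

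Let $\eta$ be any conjugation of $G$ commuting with $\delta$, and put $\theta=\eta\delta$. Write
$$G_{\mathbb R}=G^\eta,\quad K=G^\theta,\quad K_{\mathbb R}=K\cap U,\quad \mathfrak p=\mathfrak g^{-\theta},\quad \mathfrak g_{\mathbb R}=\mathfrak k_{\mathbb R}\oplus\mathfrak p_{\mathbb R},$$
$$\mathfrak g'_{\mathbb R}=\mathfrak g_{\mathbb R}\cap\mathfrak g^{\rm re},\qquad \mathfrak p'=\mathfrak p\cap\mathfrak g^{\rm re},\qquad \mathfrak g'=\chi^{-1}(\chi(\mathfrak p_{\mathbb R}))\subset\mathfrak g^{\rm re}.$$
The nilpotent cones of $\mathfrak g_{\mathbb R}$ and $\mathfrak p$ are $\mathcal N_{\mathbb R}$ and $\mathcal N_{\mathfrak p}$.

### 1.2. Previously known results

*One orbit at a time.* Kostant and Sekiguchi [S] gave a bijection $\mathcal N_{\mathbb R}/G_{\mathbb R}\leftrightarrow\mathcal N_{\mathfrak p}/K$, and Barbasch and Sepanski [BS] showed that it preserves the closure order. Vergne [V] proved that corresponding orbits are diffeomorphic, by rotating Kronheimer's solutions of Nahm's equations [Kr1]. Biquard [Bq3] and Bielawski [Bi, §3] extended her diffeomorphism to non-nilpotent orbits. Biquard treats every real orbit, using parabolic weights.

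*Across orbits.* The strongest result I know is due to Chen and Nadler [CN, Theorems 4.1 and 4.2]. They assume that all simple factors of $\mathfrak g$ are classical. Using quiver varieties, they construct:

- a continuous family of involutions of $\mathfrak g'$ joining $\eta$ to $-\theta$;
- a $K_{\mathbb R}$-equivariant homeomorphism $\mathfrak g'_{\mathbb R}\to\mathfrak p'$ that commutes with $\chi$ and maps $G_{\mathbb R}$-orbits real analytically onto $K$-orbits.

They conjecture that both statements hold in the exceptional types [CN, §1.3]. To my knowledge this has remained open, even for the nilpotent cones.

### 1.3. New results

There is no assumption on the type of $\mathfrak g$ in what follows. The first theorem proves the conjecture in a stronger, semialgebraic form.

**Theorem A.** *There is a continuous semialgebraic circle action $(\rho_\varphi)_{\varphi\in\mathbb R/2\pi\mathbb Z}$ on $\mathfrak g^{\rm re}$, depending only on $(G,U)$. It commutes with $U$ and with positive scalars, preserves every adjoint orbit, and is real analytic on each orbit. For every $\eta$ the following hold.*

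1. *The maps $\alpha_a=\rho_{a\pi/2}\circ\eta\circ\rho_{-a\pi/2}$, $a\in[0,1]$, form a continuous family of $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant involutions of $\mathfrak g^{\rm re}$, with $\alpha_0=\eta$ and $\alpha_1=-\theta$. Each $\alpha_a$ maps $G$-orbits real analytically onto $G$-orbits. It preserves $\mathfrak g'$ and satisfies $\chi\circ\alpha_a=\chi$ there.*
2. *The map $\Phi=\rho_{\pi/2}$ restricts to a semialgebraic $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant homeomorphism $\mathfrak g'_{\mathbb R}\to\mathfrak p'$ with $\chi\circ\Phi=\chi$. It maps each $G_{\mathbb R}$-orbit onto a $K$-orbit by a real analytic isomorphism. On nilpotent orbits it induces the Kostant–Sekiguchi bijection.*

The group $\mathbb R^\times$ in [CN] scales quiver data, so $t$ scales matrices by $t^2$. This is the action of positive scalars above. Equivariance under $X\mapsto-X$ is impossible: for $\mathfrak{sl}_2(\mathbb R)$ this map exchanges the two components of $\mathcal N_{\mathbb R}\setminus0$ and preserves those of $\mathcal N_{\mathfrak p}\setminus0$.

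Next we remove the condition on eigenvalues. The spaces $\mathfrak g_{\mathbb R}$ and $\mathfrak p$ usually have different real dimensions, so the target has to be modified.

For $\xi\in\mathfrak m$, let $\mathfrak l_\xi$ be the kernel of $\operatorname{ad}\xi$ and $\mathfrak n_\xi$ the sum of its positive eigenspaces. Put $\mathfrak q_\xi=\mathfrak l_\xi\oplus\mathfrak n_\xi$, and let $Q_\xi$ be the corresponding parabolic subgroup. Define the spaces of *weighted elements*
$$\widehat{\mathfrak g}=\{(\xi,X)\in\mathfrak m\times\mathfrak g: X\in\mathfrak q_\xi\},$$
$$\widehat{\mathfrak g}_{\mathbb R}=\widehat{\mathfrak g}\cap(\mathfrak p_{\mathbb R}\times\mathfrak g_{\mathbb R}),\qquad \widehat{\mathfrak p}=\widehat{\mathfrak g}\cap(i\mathfrak k_{\mathbb R}\times\mathfrak p),$$
with the subspace topology. We identify $X\in\mathfrak g$ with $(0,X)$.

Since $G/Q_\xi=U/Z_U(\xi)$, the group $G$ acts on $\mathfrak m$ by $g\star\xi=u\xi u^{-1}$, where $u\in U$ and $g\in uQ_\xi$. It acts on $\widehat{\mathfrak g}$ by $g\cdot(\xi,X)=(g\star\xi,gXg^{-1})$. For $(\xi,X)$ in $\widehat{\mathfrak g}$, $\widehat{\mathfrak g}_{\mathbb R}$, $\widehat{\mathfrak p}$ respectively, the *leaf*, *real leaf* and *symmetric leaf* through it are
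$$G\cdot(\xi,\,X+\mathfrak n_\xi),\qquad G_{\mathbb R}\cdot(\xi,\,X+\mathfrak n_\xi\cap\mathfrak g_{\mathbb R}),\qquad K\cdot(\xi,\,X+\mathfrak n_\xi\cap\mathfrak p).$$
When $\xi=0$ these are the ordinary orbits.

**Theorem B.** *The map $\Phi$ extends to a semialgebraic $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant homeomorphism $\widehat{\mathfrak g}_{\mathbb R}\to\widehat{\mathfrak p}$. It maps each real leaf onto a symmetric leaf by a real analytic isomorphism. It restricts to homeomorphisms*
$$\mathfrak g_{\mathbb R}\ \xrightarrow{\ \sim\ }\ \{(\xi,Y)\in i\mathfrak k_{\mathbb R}\times\mathfrak p':Y\in\mathfrak q_\xi\},$$
$$\{(\xi,X)\in\mathfrak p_{\mathbb R}\times\mathfrak g'_{\mathbb R}:X\in\mathfrak q_\xi\}\ \xrightarrow{\ \sim\ }\ \mathfrak p.$$

For $\mathfrak{sl}_2(\mathbb R)$, the first target is $\mathfrak p'$ with a half-space $\mathbb R_{\ge0}\times\mathbb C$ attached along each of its two nilpotent lines. The interiors of these half-spaces correspond to the two open cones of elliptic elements.

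Both theorems come from Nahm's equations for $T=(T_1,T_2,T_3):[0,\infty)\to\mathfrak m^3$:
$$\dot T_1=i[T_2,T_3],\qquad \dot T_2=i[T_3,T_1],\qquad \dot T_3=i[T_1,T_2].\tag{1}$$
Let $\mathcal M$ be the set of all bounded solutions, regarded as a subset of $\mathfrak m^3$ through $T\mapsto T(0)$. It carries three commuting actions: $U$ acts by conjugation, $SO(3)$ rotates the triple, and $c>0$ acts by $T(t)\mapsto cT(ct)$.

**Theorem C.** *There is a map $\kappa:\mathcal M\to\widehat{\mathfrak g}$ of the form $\kappa(T)=(\xi(T),\,T_1(0)+iT_2(0))$ with the following properties.*

1. *It is a homeomorphism, is $U\times\mathbb R_{>0}$-equivariant, and is natural for homomorphisms of pairs $(G,U)$.*
2. *The restriction of $\kappa^{-1}$ to each leaf is a real analytic embedding into $\mathfrak m^3$.*
3. *The action of $SO(3)$ transported to $\widehat{\mathfrak g}$ permutes the leaves.*
4. *The set $\mathcal M$ and the map $\kappa$ are semialgebraic.*

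### 1.4. Relation to earlier methods

An individual leaf corresponds to one of the moduli spaces of Kronheimer [Kr1, Kr2], Biquard [Bq1] and Kovalev [Ko]. Biquard [Bq2] proved that the hyperkähler structure of each such space is algebraic. Solutions with varying limit are studied stratum by stratum in [DKR]. What is new in Theorem C is that the identification is a homeomorphism, and is semialgebraic, across all leaves at once.

The quarter turn defining $\Phi$ is Vergne's idea. The complex gauge formalism and the use of convexity go back to Donaldson [D]. The weight $\xi(T)$ is defined by sublinear tracking of a geodesic, as in Kaimanovich [Ka]. Section 6 uses the spectral curve, whose role for adjoint orbits is explained in [Bi, §2].

The main technical point is that the estimates in Lemmas 3.1, 3.2 and 4.1 do not depend on the asymptotic type of the solution. We do not use the earlier existence theorems.

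## 2. Leaves and models

An element $g\in G$ carries $(\xi,X+\mathfrak n_\xi)$ onto $(g\star\xi,\,gXg^{-1}+\mathfrak n_{g\star\xi})$. Hence the leaves partition $\widehat{\mathfrak g}$. In the same way, real and symmetric leaves partition $\widehat{\mathfrak g}_{\mathbb R}$ and $\widehat{\mathfrak p}$.

Let $S$ be the leaf through $(\xi,X)$. Let $\mathcal O$ be the orbit of the $\mathfrak l_\xi$-component of $X$ under the Levi subgroup $L_\xi=Z_G(\xi)$. Then
$$S\cong G\times^{Q_\xi}(\mathcal O+\mathfrak n_\xi)=U\times^{Z_U(\xi)}(\mathcal O+\mathfrak n_\xi).$$
So $S$ is a connected real analytic submanifold of $\mathfrak m\times\mathfrak g$, and
$$G\times\mathfrak n_\xi\to S,\qquad(g,Y)\mapsto g\cdot(\xi,X+Y)\tag{2}$$
is a surjective real analytic submersion.

A *model* is a pair $(\tau,\sigma)\in\mathfrak m^3\times\mathfrak m^3$ such that $[\tau_j,\tau_k]=[\tau_j,\sigma_k]=0$ for all $j,k$, and $[\sigma_1,\sigma_2]=i\sigma_3$ together with its cyclic permutations. A model gives a bounded solution of (1),
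$$T^{\tau,\sigma}(t)=\tau+\frac{\sigma}{1+t}.$$
Let $S(\tau,\sigma)$ be the leaf through the *model point* $(\tau_3,\ \tau_1+i\tau_2+\sigma_1+i\sigma_2)$.

**Lemma 2.1.** *Every leaf contains a model point. For $(\xi,X)\in S(\tau,\sigma)$,*
$$\xi=0\iff\tau_3=0,\qquad X\in\mathfrak g^{\rm re}\iff\tau_2=0.\tag{3}$$

*Proof.* Choose a point $(\xi,X)$ of the leaf with $X\in\mathfrak l_\xi$, and put $\tau_3=\xi$. After conjugating by $L_\xi$, the semisimple part of $X$ lies in a $*$-stable Cartan subalgebra of $\mathfrak l_\xi$. Write it as $\tau_1+i\tau_2$.

The nilpotent part of $X$ lies in the centralizer of $\tau$, which is reductive and $*$-stable. By Jacobson–Morozov it comes from a homomorphism $SL_2(\mathbb C)\to Z_G(\tau)$. After conjugating in $Z_G(\tau)$, this homomorphism takes $SU(2)$ into $U$. This gives $\sigma$.

Everywhere on $S(\tau,\sigma)$, the weight $\xi$ is conjugate to $\tau_3$ and $X$ has the eigenvalues of $\tau_1+i\tau_2$. This proves (3). ∎

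## 3. The weight of a bounded solution

**Lemma 3.1.** *For $T\in\mathcal M$, the norm $|T(t)|$ is nonincreasing. The set $\mathcal M$ is closed in $\mathfrak m^3$. There are constants $C$ and $\epsilon\in(0,1)$ such that every $T\in\mathcal M$ with $|T(0)|\le1$ satisfies*
$$\int_t^\infty|\dot T|\le Ct^{-\epsilon}\qquad(t>0).\tag{4}$$

*Proof.* Equation (1) says $\dot T=-\operatorname{grad}\phi$ for the cubic $\phi(T)=-\langle T_1,i[T_2,T_3]\rangle$. Hence
$$\tfrac{d}{dt}|T|^2=-6\phi,\qquad \dot\phi=-|\dot T|^2.$$
If $\phi$ were ever negative, $|T|^2$ would grow at least linearly. So $\phi\ge0$ along a bounded solution, $|T|$ is nonincreasing, and $6t\,\phi(T(t))\le|T(0)|^2$.

By continuous dependence on initial values, the bound $|T(t)|\le|T(0)|$ passes to any maximal solution starting in the closure of $\mathcal M$. Such a solution is therefore global and bounded, so $\mathcal M$ is closed.

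The Łojasiewicz gradient inequality [Ł] gives $|\phi|^{1-\epsilon}\le C_1|\operatorname{grad}\phi|$ near $0$, for some $\epsilon\in(0,1)$. By homogeneity it holds on the unit ball after changing $C_1$. While $\phi>0$ we obtain
$$-\tfrac{d}{dt}\phi^\epsilon=\epsilon\phi^{\epsilon-1}|\dot T|^2\ge(\epsilon/C_1)|\dot T|.$$
If $\phi$ reaches $0$, the solution is constant from then on. Integrating and using $\phi(T(t))\le1/(6t)$ gives (4). ∎

Write $X(t)=T_1(t)+iT_2(t)$ and $H(t)=T_3(t)$. Then (1) becomes
$$\dot X=-[H,X],\qquad \dot H=-\tfrac12[X,X^*].\tag{5}$$
Let $g=g_T:[0,\infty)\to G$ solve $\dot g=-Hg$ with $g(0)=1$. Then $X(t)=g(t)X(0)g(t)^{-1}$.

Call a path $k(t)$ of invertible matrices *tame* if $|k(t)|+|k(t)^{-1}|=e^{o(t)}$ as $t\to\infty$. Tame paths form a group.

**Lemma 3.2.** *For $T\in\mathcal M$ there is a unique $\xi=\xi(T)\in\mathfrak m$ such that $g(t)e^{t\xi}$ is tame. It depends continuously on $T$, and*
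$$\xi=-\lim_{t\to\infty}\frac1{2t}\log\big(g(t)^*g(t)\big).\tag{6}$$

*Proof.* Give the positive definite Hermitian matrices the metric $\operatorname{tr}(p^{-1}\dot p\,p^{-1}\dot p)$, with distance $d$. This is a Hadamard manifold [BH, II.10]. Its distance function is jointly convex, and its geodesics through $1$ are the paths $e^{ta}$ with $a$ Hermitian. Moreover $|a-b|\le d(e^a,e^b)$.

Put $p=g^*g$. For $k=ge^{t\xi}$ we have $d(p(t),e^{-2t\xi})=|\log(k^*k)|$. So $k$ is tame exactly when this distance is $o(t)$. The inequality $|a-b|\le d(e^a,e^b)$ now gives uniqueness.

For existence and continuity we may rescale and assume $|T(0)|\le1$. We have $\dot p=-2g^*Hg$. The covariant acceleration of $p$ is
$$\ddot p-\dot p\,p^{-1}\dot p=-2g^*\dot Hg,$$
and it has length $2|\dot H|$. For $t>0$ write $p(t)=e^{-2t\xi_t}$. The Cartan decomposition of $G$ shows that $\xi_t\in\mathfrak m$.

Fix $t_1>0$ and put $\varrho(t)=d(p(t),e^{-2t\xi_{t_1}})$. Then $\varrho(0)=\varrho(t_1)=0$. Convexity of $d$ gives $\ddot\varrho\ge-2|\dot H|$ wherever $\varrho>0$. By (4),
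$$w(t):=\int_0^t\!\!\int_r^\infty2|\dot H(r')|\,dr'\,dr\le C't^{1-\epsilon}.$$
The function $\varrho-w$ is convex wherever it is positive, and it is nonpositive at $0$ and $t_1$. Hence $\varrho\le w$ on $[0,t_1]$, and
$$2t\,|\xi_t-\xi_{t_1}|\le d(p(t),e^{-2t\xi_{t_1}})\le C't^{1-\epsilon}\qquad(0<t\le t_1).$$
So $\xi_t$ converges to some $\xi\in\mathfrak m$, uniformly in $T$. Each $\xi_t$ is continuous in $T$, hence so is $\xi$. Letting $t_1\to\infty$ gives $d(p(t),e^{-2t\xi})\le C't^{1-\epsilon}$, which proves tameness. ∎

For $W\in\mathfrak g$ put $W(t)=g(t)Wg(t)^{-1}$. By Lemma 3.2, $|W(t)|$ and $|e^{-t\operatorname{ad}\xi}W|$ agree up to a factor $e^{o(t)}$. Therefore
$$\begin{aligned}&W(t)\text{ grows at most polynomially}\ \Longrightarrow\ W\in\mathfrak q_\xi,\\ &W\in\mathfrak n_\xi\ \Longrightarrow\ W(t)\text{ decays exponentially.}\end{aligned}\tag{7}$$
In particular $X(0)\in\mathfrak q_\xi$, and we obtain a continuous map
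$$\kappa:\mathcal M\to\widehat{\mathfrak g},\qquad\kappa(T)=(\xi(T),X(0)).$$
By (6), it is $U\times\mathbb R_{>0}$-equivariant and natural in $(G,U)$. For a model solution, $g(t)=e^{-t\tau_3}(1+t)^{-\sigma_3}$. Hence $\kappa(T^{\tau,\sigma})$ is the model point.

**Lemma 3.3.** *The map $\kappa$ is a homeomorphism onto a closed subset of $\mathfrak m\times\mathfrak g$.*

*Proof.* Suppose $\kappa(T)=\kappa(T')$. Then $k=g_{T'}g_T^{-1}$ is tame and $k(0)=1$. Define operators on matrices by
$$\mathsf Ha=H'a-aH,\qquad \mathsf Xa=X'a-aX.$$
They satisfy (5), and $\mathsf H$ is self-adjoint. Also $\dot k=-\mathsf Hk$ and $\mathsf Xk=0$. For $\psi=|k|^2$ we get
$$\dot\psi=-2\langle\mathsf Hk,k\rangle,\qquad \ddot\psi=4|\mathsf Hk|^2+\langle[\mathsf X,\mathsf X^*]k,k\rangle=4|\mathsf Hk|^2+|\mathsf X^*k|^2.$$
By Cauchy–Schwarz, $\log\psi$ is convex. It is $o(t)$, so it is nonincreasing, and $|k|^2\le n$. By symmetry $|k^{-1}|^2\le n$.

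The singular values $\lambda_j$ of $k$ thus satisfy $\sum_j(\lambda_j^2+\lambda_j^{-2})\le2n$, so $k$ is unitary. Then $\dot k(0)=H(0)-H'(0)$ is both Hermitian and skew-Hermitian, so it vanishes. Hence $T=T'$.

In particular $\kappa$ does not vanish on the compact set $\{T\in\mathcal M:|T(0)|=1\}$. By homogeneity, $|\kappa(T)|\ge c|T(0)|$ for some $c>0$. So $\kappa$ is a proper continuous injection. ∎

## 4. Deforming a bounded solution

Throughout this section fix $T\in\mathcal M$ with $|T(0)|\le1$, and write $\kappa(T)=(\xi,X_0)$.

On matrix-valued functions on $[0,\infty)$ consider the derivations $\nabla_0=d/dt$ and $\nabla_j=i\operatorname{ad}T_j$ for $j=1,2,3$. Put
$$\Delta s=\sum_{\nu=0}^3\nabla_\nu^2s=\ddot s-\sum_{j=1}^3[T_j,[T_j,s]],\qquad|\nabla s|^2=\sum_{\nu=0}^3|\nabla_\nu s|^2.$$
Then
$$\tfrac12\tfrac{d^2}{dt^2}|s|^2=|\nabla s|^2+\langle\Delta s,s\rangle.\tag{8}$$
Let $F$ and $E$ be the Banach spaces of continuous, respectively $C^2$, matrix-valued functions for which the following norms are finite:
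$$\|f\|_F=\sup|f|+\int_0^\infty(1+t)|f|\,dt,$$
$$\|s\|_E=\sup|s|+\sup|\nabla s|+\Big(\int_0^\infty(1+t)|\nabla s|^2dt\Big)^{1/2}+\|\Delta s\|_F.$$
By Cauchy–Schwarz,
$$\|(\nabla_\nu a)(\nabla_{\nu'}b)\|_F\le\|a\|_E\|b\|_E.\tag{9}$$
We also have $\Delta(ab)=(\Delta a)b+a\Delta b+2\sum_\nu\nabla_\nu a\nabla_\nu b$. So $E$ is a unital algebra with $\|ab\|_E\le C\|a\|_E\|b\|_E$, where $C$ does not depend on $T$. In particular $s\mapsto e^s$ is analytic on $E$.

Let $E_{\mathfrak m}$ and $F_{\mathfrak m}$ be the closed real subspaces of $\mathfrak m$-valued functions.

**Lemma 4.1.** *The map $E_{\mathfrak m}\to\mathfrak m\times F_{\mathfrak m}$, $s\mapsto(s(0),\Delta s)$, is an isomorphism. The norm of its inverse is bounded independently of $T$.*

*Proof.* If $\Delta s=0$ and $s(0)=0$, then $|s|^2$ is convex by (8), is bounded, and vanishes at $0$. So $s=0$.

Now let $(v,f)\in\mathfrak m\times F_{\mathfrak m}$ and put $M=|v|+\|f\|_F$. For $t_1\ge1$ solve
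$$\Delta s=f\ \text{ on }[0,t_1],\qquad s(0)=v,\qquad\dot s(t_1)=0.$$
This is possible because, by (8), the homogeneous problem has only the zero solution.

Where $s\ne0$, equation (8) gives $\frac{d^2}{dt^2}|s|\ge-|f|$. Consider
$$|s(t)|-|v|-\int_0^t\!\!\int_r^{t_1}|f(r')|\,dr'\,dr.$$
This function vanishes at $0$ and is convex wherever it is positive. If it is positive at $t_1$, its derivative vanishes there. It is therefore nowhere positive, and $|s|\le M$.

Since $|T|\le1$, the equation gives $|\ddot s|\le5M$. Taylor's formula on intervals of length $1/2$ then gives $|\dot s|\le CM$, and hence $|\nabla s|\le CM$. Multiplying (8) by $1+t$ and integrating gives
$$\int_0^{t_1}(1+t)|\nabla s|^2=-\langle v,\dot s(0)\rangle+\tfrac12|v|^2-\tfrac12|s(t_1)|^2-\int_0^{t_1}(1+t)\langle f,s\rangle\le CM^2.$$
All these constants are absolute. Let $t_1\to\infty$ along a sequence for which $\dot s(0)$ converges. The limit solves the problem on $[0,\infty)$ and satisfies $\|s\|_E\le CM$. ∎

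Call two bounded solutions *equivalent*, written $T\sim T'$, if
$$\int_0^\infty(1+t)\operatorname{dist}\big(T(t),\,U\cdot T'(t)\big)^2dt<\infty.$$
This is an equivalence relation. It is preserved by rotations and by scaling.

**Proposition 4.2.** *There is a real analytic map $(v,Y)\mapsto s\in E_{\mathfrak m}$, defined near $0$ in $\mathfrak m\times\mathfrak n_\xi$ and vanishing at $0$, and there are solutions $T'=T'(v,Y)\in\mathcal M$, such that:*

- *(a) $T'(0)$ is real analytic in $(v,Y)$;*
- *(b) $g_{T'}(t)=u(t)e^{s(t)}g_T(t)e^{-v}$ with $u(t)\in U$;*
- *(c) $\kappa(T')=e^v\cdot(\xi,X_0+Y)$;*
- *(d) $T'\sim T$.*

*Moreover, there is $r>0$, independent of $T$, such that $e^v\cdot\kappa(T)\in\kappa(\mathcal M)$ for all $v\in\mathfrak m$ with $|v|<r$.*

*Proof.* For $\mathfrak g$-valued paths $(B,Z)$ consider the equations
$$\dot Z+[B,Z]=0,\qquad \mu(B,Z):=\dot B+\dot B^*+[B,B^*]+[Z,Z^*]=0.\tag{10}$$
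When $B$ is Hermitian, these are the equations (5). A path $k$ in $G$ acts by
$$k\cdot(B,Z)=(kBk^{-1}-\dot kk^{-1},\ kZk^{-1}).$$
This action preserves the first equation. If $k$ takes values in $U$, it preserves both.

Put $Y(t)=g_T(t)Yg_T(t)^{-1}$. The pair $(H,X+Y(\cdot))$ solves the first equation. Define
$$\mathcal F(s,Y)=\mu\big(e^s\cdot(H,X+Y(\cdot))\big),\qquad s\in E_{\mathfrak m},\ Y\in\mathfrak n_\xi.$$
This is an $\mathfrak m$-valued function of $t$. We claim that $\mathcal F$ is a real analytic map into $F_{\mathfrak m}$.

First let $Y=0$. Put
$$k=e^s,\qquad\partial_\pm=\tfrac d{dt}\pm\operatorname{ad}H,\qquad b=(\partial_+k)k^{-1},\qquad c=[X,k]k^{-1}.$$
Then $k\cdot(H,X)=(H-b,X-c)$. Expanding, and using $\mu(H,X)=0$, gives
$$\mathcal F(s,0)=-N-N^*+[b,b^*]+[c,c^*],\qquad N=\partial_-b-[X^*,c].$$
The equation $\dot H=i[T_1,T_2]$ gives $\partial_-\partial_+-\operatorname{ad}X^*\operatorname{ad}X=\Delta$. Hence
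$$N=(\Delta k)k^{-1}+(\partial_+k)(\partial_-k^{-1})-[X,k]\,[X^*,k^{-1}].$$
Apart from undifferentiated factors $k^{\pm1}$, every term of $\mathcal F(s,0)$ thus consists either of one factor $\Delta k$ or of two factors $\nabla_\nu k^{\pm1}$. By (9), $\mathcal F(\cdot,0)$ is analytic into $F_{\mathfrak m}$, and its second derivative on the unit ball is bounded independently of $T$. Its derivative at $0$ is $-2\Delta$.

The difference $\mathcal F(s,Y)-\mathcal F(s,0)$ is a polynomial in $k^{\pm1}$, $X$, $X^*$, $Y(t)$ and $Y(t)^*$. Each monomial contains $Y(t)$ or $Y(t)^*$. By (7), the map $Y\mapsto Y(\cdot)$ is a linear map $\mathfrak n_\xi\to F$. This proves the claim.

Lemma 4.1 and the analytic implicit function theorem now give $s=s(v,Y)$ near $(0,0)$, with $s(0)=v$ and $\mathcal F(s,Y)=0$. For $Y=0$, the bounds on the inverse of the linearization and on the second derivative are independent of $T$. So for $Y=0$ the contraction mapping argument gives a solution for all $|v|<r$, with $r$ independent of $T$.

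Given such a solution, put $(B,Z)=e^s\cdot(H,X+Y(\cdot))$. Let $u(t)\in U$ solve $\dot u=\frac12u(B-B^*)$ with $u(0)=1$. Then
$$(H',X')=u\cdot(B,Z)=\big(\tfrac12u(B+B^*)u^{-1},\ uZu^{-1}\big)$$
is a bounded solution of (5). This is $T'$, and (a) follows from the construction.

For (b), both sides solve $\dot g=-H'g$ with $g(0)=1$.

For (d), note that $B-H=-b$ and $Z-X=-c+kY(t)k^{-1}$ both lie in $L^2((1+t)dt)$.

For (c), we have $X'(0)=e^v(X_0+Y)e^{-v}$. Write $e^v=u_0q$ with $u_0\in U$ and $q\in Q_\xi$, and put $\xi'=u_0\xi u_0^{-1}=e^v\star\xi$. By (b),
$$g_{T'}e^{t\xi'}=ue^s\,(g_Te^{t\xi})\,(e^{-t\xi}q^{-1}e^{t\xi})\,u_0^{-1}.$$
The paths $e^{-t\xi}q^{\pm1}e^{t\xi}$ are bounded for $t\ge0$, so every factor is tame. Hence $\xi(T')=\xi'$. ∎

## 5. Proof of Theorem C(1)–(3)

**Part (1).** By Lemma 3.3 it remains to show that $\kappa(\mathcal M)$ is dense in $\widehat{\mathfrak g}$.

The image is stable under $U$. The action of $G$ commutes with positive scalars, so by Proposition 4.2 the image is also stable under every $e^v$ with $v\in\mathfrak m$ and $|v|<r$. These elements together generate $G$.

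If $X\in\mathfrak q_\xi$ is semisimple, it is $Q_\xi$-conjugate into a $*$-stable Cartan subalgebra containing $\xi$. So $(\xi,X)$ lies in the $G$-orbit of a model point with $\sigma=0$, and hence in the image. Semisimple elements are dense in $\mathfrak q_\xi$, so the image is dense.

**Part (2).** Let $S$ be a leaf and let $\kappa(T)=(\xi,X_0)\in S$. After rescaling, assume $|T(0)|\le1$. In the coordinates $\gamma=u_0e^v$ on $G$, with $u_0\in U$ and $v\in\mathfrak m$, the composite of (2) with $\kappa^{-1}$ is
$$(u_0,v,Y)\mapsto u_0\,T'(v,Y)\,u_0^{-1}$$
near $(1,0,0)$. This is analytic by (a). Since (2) is a submersion, $\kappa^{-1}|_S$ is analytic. It is a homeomorphism onto its image, so it remains to show that it is an immersion.

Every tangent vector to $S$ at $(\xi,X_0)$ is the velocity at $\lambda=0$ of a curve
$$e^{\lambda W}\cdot(\xi,X_0+\lambda Y),\qquad W\in\mathfrak g,\ Y\in\mathfrak n_\xi.$$
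Let $T^\lambda$ be the corresponding solutions, and suppose that $\partial_\lambda T^\lambda(0)=0$ at $\lambda=0$. The $\mathfrak g$-component of the tangent vector then vanishes, because it is the derivative of $T_1^\lambda(0)+iT_2^\lambda(0)$.

By smooth dependence on initial values, $\partial_\lambda g_{T^\lambda}(t)=0$ at $\lambda=0$ for each $t$. By (b),
$$g_{T^\lambda}^*\,g_{T^\lambda}=e^{-\lambda W^*}g_T^*\,e^{2s_\lambda}\,g_T\,e^{-\lambda W},$$
where $s_\lambda$ is an analytic curve in $E_{\mathfrak m}$ vanishing at $\lambda=0$. Differentiating gives
$$W(t)+W(t)^*=2\,\partial_\lambda s_\lambda(t)\big|_{\lambda=0},\qquad\text{where }W(t)=g_T(t)Wg_T(t)^{-1}.$$
So $W(t)+W(t)^*$ is bounded. Then
$$\tfrac d{dt}\big(W(t)-W(t)^*\big)=-[H,\,W(t)+W(t)^*]$$
is bounded too. Thus $W(t)=O(1+t)$, and $W\in\mathfrak q_\xi$ by (7). It follows that $e^{\lambda W}\star\xi=\xi$, so the $\mathfrak m$-component of the tangent vector also vanishes.

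**Part (3).** We show that the sets $\kappa^{-1}(S)$ are exactly the equivalence classes of $\sim$.

By (d) and the submersion (2), the class of $\kappa^{-1}(\xi,X)$ is locally constant on a leaf. Leaves are connected, so it is constant. Every leaf contains a model point. It therefore suffices to show that equivalent model solutions are $U$-conjugate.

Suppose $T^{\tau,\sigma}\sim T^{\tau',\sigma'}$. Since $\int_0^\infty dt/(1+t)=\infty$, there are numbers $\varepsilon_m=1/(1+t_m)\to0$ and elements $u_m\in U$ with
$$u_m\cdot(\tau+\varepsilon_m\sigma)=\tau'+\varepsilon_m\sigma'+o(\varepsilon_m).$$
Pass to a subsequence and conjugate $(\tau',\sigma')$ so that $u_m\to1$. Then $\tau'=\tau$, and
$$(u_m\cdot\tau-\tau)/\varepsilon_m\to\sigma'-\sigma.$$
So $\sigma'-\sigma$ is tangent at $\tau$ to the compact submanifold $U\cdot\tau$. That is, $\sigma_j'-\sigma_j=[y,\tau_j]$ for some $y\in\operatorname{Lie}U$. But $\sigma_j'-\sigma_j$ commutes with $\tau_j$, and $\operatorname{ad}\tau_j$ is semisimple. Hence $\sigma'=\sigma$.

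Rotations preserve $\sim$, so they permute the leaves. ∎

Explicitly, $R\in SO(3)$ takes $S(\tau,\sigma)$ to $S(R\tau,R\sigma)$. The triple $\sigma$ defines a homomorphism $SU(2)\to Z_U(\tau)$, and $R\sigma$ is conjugate to $\sigma$ under its image. Therefore
$$R\cdot S(\tau,\sigma)=S(R\tau,\sigma).\tag{11}$$
Since $R$ acts linearly on $\mathfrak m^3$, part (2) shows that $R$ is a real analytic isomorphism between these two leaves.

## 6. Proof of Theorem C(4)

We use the Tarski–Seidenberg theorem, triangulation, and the dimension theory of semialgebraic sets [BCR, Chapters 2 and 9].

The set $\mathcal M$ for $G$ is the intersection of $\mathfrak m^3$ with the corresponding set for $GL_n$, and $\kappa$ is obtained by restriction. So we may assume $G=GL_n(\mathbb C)$.

For $T\in\mathfrak m^3$ put
$$A_T(\zeta)=X+2\zeta H-\zeta^2X^*=(1-\zeta^2)T_1+i(1+\zeta^2)T_2+2\zeta T_3.$$
We view $A_T$ as a section of $\mathfrak g\otimes\mathscr O(2)$ on $\mathbb P^1$. The map $T\mapsto A_T$ identifies $\mathfrak m^3$ with a real form of $H^0(\mathfrak g\otimes\mathscr O(2))$.

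The coefficient vector $(1-\zeta^2,\,i(1+\zeta^2),\,2\zeta)$ is isotropic. So for each $\zeta\in\mathbb P^1$ there is $R\in SO(3)$ such that $A_T(\zeta)$ is a fixed nonzero multiple of $(RT)_1+i(RT)_2$, for all $T$.

Equations (5) give the Lax equation $\dot A_T=-[H-\zeta X^*,A_T]$. If $\kappa(T)\in S(\tau,\sigma)$, then $T\sim T^{\tau,\sigma}$, so the limit of $T(t)$ is $U$-conjugate to $\tau$. Hence
$$\det(z-A_{T(0)}(\zeta))=\det(z-A_\tau(\zeta))\quad\text{for all }z,\zeta.\tag{12}$$

Let $\Sigma\subset\mathfrak m^3$ be the semialgebraic set defined by the following conditions:

- (i) $X$ has distinct eigenvalues;
- (ii) for every $\zeta\in\mathbb P^1$ the matrix $A_T(\zeta)$ is regular, meaning that its centralizer has dimension $n$;
- (iii) $\det(z-A_T(\zeta))\equiv\det(z-A_\tau(\zeta))$ for some triple $\tau$ of real diagonal matrices.

Put $\mathcal M^\circ=\mathcal M\cap\Sigma$ and $d=2n^2+n$. The set $\mathcal M^\circ$ is closed in $\Sigma$. It is open in $\mathcal M$, because (i) and (ii) are open conditions and (iii) holds on $\mathcal M$ by (12).

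**Step 1: $\dim\Sigma\le d$.** Consider the polynomial map
$$P:H^0(\mathfrak g\otimes\mathscr O(2))\to\bigoplus_{j=1}^nH^0(\mathscr O(2j)),\qquad A\mapsto(\operatorname{tr}A^j)_j.$$
Its differential at $A$ is induced by the bundle map
$$\mathfrak g\otimes\mathscr O(2)\to\bigoplus_j\mathscr O(2j),\qquad B\mapsto(j\operatorname{tr}A^{j-1}B)_j.$$
Suppose $A$ is regular at every point. Then $1,A,\dots,A^{n-1}$ are pointwise independent, so this bundle map is surjective. Its kernel contains the image of $\operatorname{ad}A:\mathfrak g\otimes\mathscr O\to\mathfrak g\otimes\mathscr O(2)$. Both have rank $n^2-n$ at every point, so they are equal.

The kernel is thus a quotient of a trivial bundle on $\mathbb P^1$, and its $H^1$ vanishes. So $P$ is a submersion at $A$, with fibres of complex dimension
$$3n^2-\sum_{j=1}^n(2j+1)=2n^2-2n.$$
Since $\mathfrak m^3$ is totally real, the fibres of $P|_\Sigma$ have real dimension at most $2n^2-2n$. By (iii), $\dim P(\Sigma)\le3n$. Adding these gives the bound.

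**Step 2: $\mathcal M^\circ$ is a topological manifold of dimension $d$.** A Hermitian matrix $\xi$ is equivalent to the filtration of $\mathbb C^n$ by the spaces $\bigoplus_{w\ge\lambda}\ker(\xi-w)$, $\lambda\in\mathbb R$. The condition $X\in\mathfrak q_\xi$ says that $X$ preserves this filtration.

Suppose $X$ has distinct eigenvalues $x_1,\dots,x_n$. An $X$-stable filtration then amounts to a real weight $w_j$ for each eigenline. To recover $\xi$, order the eigenlines by decreasing weight, apply Gram–Schmidt, and give the resulting orthogonal lines those weights.

On a small open set of such $X$, number the eigenvalues continuously. The map $(X,w)\mapsto(\xi,X)$ is a bijection onto the part of $\widehat{\mathfrak g}$ lying over this open set. It is continuous on each of the finitely many closed chambers of weights, hence continuous. It is proper because $|\xi|=|w|$. So it is a homeomorphism, and it gives a chart of dimension $2n^2+n$. The claim follows from Theorem C(1).

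In these coordinates, $(\xi,X)$ lies in $S(\tau,0)$, where
$$\tau_1+i\tau_2=\operatorname{diag}(x_j),\qquad\tau_3=\operatorname{diag}(w_j).\tag{13}$$

**Step 3: $\mathcal M^\circ$ is dense in $\mathcal M$.** The leaves (13) have dense union in $\widehat{\mathfrak g}$. So it suffices to show that (ii) holds on a dense subset of each of them.

The joint eigenvalues of $\tau$ are $n$ distinct points of $\mathbb R^3$. For all but finitely many $\zeta$, the matrix $A_\tau(\zeta)$ has distinct eigenvalues. For those $\zeta$, (12) shows that $A_T(\zeta)$ is regular on the whole leaf.

Fix one of the remaining $\zeta$, let $R$ be the associated rotation, and put $\tau'=R\tau$. By (11), we must show that $X$ is regular on a dense open subset of $S(\tau',0)$.

Put $x=\tau_1'+i\tau_2'$. On each eigenspace of $x$, the matrix $\tau_3'$ has distinct eigenvalues. So $\mathfrak n_{\tau_3'}$ contains an element that commutes with $x$ and is a single Jordan block on each eigenspace of $x$. Regular elements therefore form a nonempty Zariski open subset of $x+\mathfrak n_{\tau_3'}$. By (2), they give a dense open subset of the leaf. Intersecting finitely many dense open sets finishes this step.

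**Step 4: $\mathcal M$ is semialgebraic.** Triangulate $\Sigma$, so that it is a finite disjoint union of semialgebraic open simplices. By Step 1, those of dimension $d$ are open in $\Sigma$.

Let $\Gamma$ be such a simplex. The set $\mathcal M^\circ\cap\Gamma$ is closed in $\Gamma$. It is a $d$-manifold by Step 2, so it is open in $\Gamma$ by invariance of domain. Thus it is empty or equal to $\Gamma$.

The union of the simplices of smaller dimension contains no nonempty open subset of a $d$-manifold. By Step 3, $\mathcal M$ is therefore the closure of the union of the $d$-simplices it contains. So $\mathcal M$ is semialgebraic.

**Step 5: $\kappa$ is semialgebraic.** On $\mathcal M^\circ$, equations (12) and (13) give
$$\det(z-A_T(\zeta))=\prod_j\big(z-x_j-2w_j\zeta+\bar x_j\zeta^2\big).$$
The $x_j$ are distinct, so this identity determines the weight $w_j$ of each eigenline of $X$. By the description in Step 2, the graph of $\kappa|_{\mathcal M^\circ}$ is semialgebraic. The graph of the continuous map $\kappa$ is its closure. ∎

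## 7. Proofs of Theorems A and B

Transport the action of $SO(3)$ to $\widehat{\mathfrak g}$ by $\kappa$. By Theorem C, this action is continuous and semialgebraic. It commutes with $U$ and with positive scalars. By naturality it also commutes with $(\xi,X)\mapsto(\theta\xi,\theta X)$.

**Two half turns.** The rotation $D_3=\operatorname{diag}(-1,-1,1)$ fixes $H$ and negates $X$. The rotation $D_2=\operatorname{diag}(-1,1,-1)$ sends $(H,X)$ to $(-H,-X^*)$, so it replaces $g_T$ by $(g_T^*)^{-1}$. By (6),
$$D_3(\xi,X)=(\xi,-X),\qquad D_2(\xi,X)=(-\xi,-X^*)=(\delta\xi,\delta X).$$
Hence $\theta D_2(\xi,X)=(\eta\xi,\eta X)$, and this involution has fixed set $\widehat{\mathfrak g}_{\mathbb R}$. Likewise $\theta D_3(\xi,X)=(\theta\xi,-\theta X)$, with fixed set $\widehat{\mathfrak p}$.

**The quarter turn.** Define
$$\rho_\varphi(T)=(T_1,\ T_2\cos\varphi+T_3\sin\varphi,\ -T_2\sin\varphi+T_3\cos\varphi),\qquad\Phi=\rho_{\pi/2}.$$
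Thus $\Phi(T)=(T_1,T_3,-T_2)$. In $SO(3)$ we have $\Phi D_2\Phi^{-1}=D_3$, so
$$\Phi\circ\theta D_2\circ\Phi^{-1}=\theta D_3.\tag{14}$$
Therefore $\Phi$ restricts to a semialgebraic $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant homeomorphism $\widehat{\mathfrak g}_{\mathbb R}\to\widehat{\mathfrak p}$.

By (3) and (11), $\Phi$ exchanges the conditions $\xi=0$ and $X\in\mathfrak g^{\rm re}$. This gives the two displayed homeomorphisms in Theorem B.

**Real and symmetric leaves.** Let $S$ be a leaf containing a point $(\xi,X)\in\widehat{\mathfrak g}_{\mathbb R}$. It is stable under $\theta D_2$. By (14), the analytic isomorphism $S\to\Phi(S)$ restricts to an analytic isomorphism of fixed submanifolds
$$S\cap\widehat{\mathfrak g}_{\mathbb R}\to\Phi(S)\cap\widehat{\mathfrak p}.$$

The submersion (2) intertwines $\eta\times\eta$ with $\theta D_2$. A surjective linear map that intertwines two involutions is surjective on their fixed subspaces. Hence
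$$G_{\mathbb R}\times(\mathfrak n_\xi\cap\mathfrak g_{\mathbb R})\to S\cap\widehat{\mathfrak g}_{\mathbb R}$$
is a submersion. The sets $G_{\mathbb R}^0\cdot(\xi,X+\mathfrak n_\xi\cap\mathfrak g_{\mathbb R})$ are thus open and connected, and they partition $S\cap\widehat{\mathfrak g}_{\mathbb R}$. So they are its connected components. Since $G_{\mathbb R}=K_{\mathbb R}G_{\mathbb R}^0$, the real leaves in $S$ are exactly the $K_{\mathbb R}$-saturations of these components.

The same argument applies on the symmetric side, using $\theta\times(-\theta)$ and $K=K_{\mathbb R}K^0$. It shows that the symmetric leaves in $\Phi(S)$ are the $K_{\mathbb R}$-saturations of the components of $\Phi(S)\cap\widehat{\mathfrak p}$. As $\Phi$ is $K_{\mathbb R}$-equivariant, it matches real leaves with symmetric leaves. This proves Theorem B.

**Real eigenvalues.** By (3), the subset $\mathfrak g^{\rm re}\subset\widehat{\mathfrak g}$ is the union of the leaves $S(\tau,\sigma)$ with $\tau_2=\tau_3=0$. These leaves are the adjoint orbits in $\mathfrak g^{\rm re}$. Every $\rho_\varphi$ fixes such a $\tau$, so by (11) it preserves each of these orbits. By Theorem C(2), the circle acts real analytically on each.

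On $\mathfrak g^{\rm re}$, equation (14) reads $\Phi\eta\Phi^{-1}=-\theta$. So $\alpha_a$ is a continuous family of equivariant involutions from $\eta$ to $-\theta$. It maps an orbit $\mathcal O$ real analytically onto $\eta(\mathcal O)$. The involution of $\mathfrak g/\!/G$ induced by $\eta$ fixes $\chi(\mathfrak p_{\mathbb R})$ pointwise, so $\chi\circ\alpha_a=\chi$ on $\mathfrak g'$. This proves Theorem A(1).

Theorem A(2) follows by restricting Theorem B, except for its last sentence. For a model, put $e=\sigma_1+i\sigma_2$, $f=e^*$ and $h=[e,f]=2\sigma_3$. Rotating the model solution gives
$$\Phi\big(\tau_3,\ \tau_1+i\tau_2+e\big)=\big(-\tau_2,\ \tau_1+i\tau_3+\tfrac12(e+f+ih)\big).\tag{15}$$
Every nilpotent $G_{\mathbb R}$-orbit contains an element $e$ of an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f=-\theta e=e^*$. The Kostant–Sekiguchi bijection sends its orbit to the $K$-orbit of $\frac12(e+f+ih)$ [CM, §§9.4–9.5]. This is (15) with $\tau=0$. ∎

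*Remark.* In [CN, §4.1], the spaces $\mathfrak g'_{\mathbb R}$ and $\mathfrak p'$ are defined by intersecting with $\mathfrak g'$ instead of $\mathfrak g^{\rm re}$. This gives the same sets. Indeed, let $X$ lie in our $\mathfrak g'_{\mathbb R}$ or $\mathfrak p'$. The solution $\kappa^{-1}(0,X)$ is fixed by $\theta D_2$ or $\theta D_3$, so $T_1(t)\in\mathfrak p_{\mathbb R}$. Also $T_2,T_3\to0$. Hence $\chi(X)=\chi(T_1(\infty))\in\chi(\mathfrak p_{\mathbb R})$.

## 8. Consequences

The following is immediate from Theorem A.

**Corollary 8.1.** *In every type, the closures of nilpotent orbits that correspond under the Kostant–Sekiguchi bijection are semialgebraically and $K_{\mathbb R}$-equivariantly homeomorphic, compatibly with their stratifications by orbits.*

The applications in [CN, §1.2 and §5] use the classical-type hypothesis only through the homeomorphism of Theorem A(2). They therefore extend to all types. They include the equivalence $D_{G_{\mathbb R}}(\mathcal N_{\mathbb R})\simeq D_K(\mathcal N_{\mathfrak p})$. They also include the identification of Grinberg's nearby cycles sheaf with the real Springer sheaf, conjectured by Chen, Vilonen and Xue.

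Theorem B also applies to degenerations of elliptic orbits, which lie outside $\mathfrak g'_{\mathbb R}$. Let $x\in\mathfrak k_{\mathbb R}$, $\mathcal O=G_{\mathbb R}\cdot x$ and $\xi=ix$. Consider the proper map attached to the $\theta$-stable parabolic $Q_\xi$,
$$\pi:V=K\times^{K\cap Q_\xi}(\mathfrak n_\xi\cap\mathfrak p)\to\mathcal N_{\mathfrak p}.$$
Here $V$ is the symmetric leaf through $(\xi,0)$, and $\pi(\xi',Y)=Y$. By (15), $\Phi(0,x)=(\xi,0)$, so $\Phi$ identifies $\mathcal O$ with $V$.

Define $j:\mathcal O\times(0,1]\to\mathfrak g_{\mathbb R}\times[0,1]$ by $j(y,t)=(ty,t)$. For a local system $\mathcal L$ on $\mathcal O$, its nearby cycles are
$$\Psi(\mathcal L)=(Rj_*\mathrm{pr}_1^*\mathcal L)|_{t=0}.$$

**Corollary 8.2.** *The complex $\Psi(\mathcal L)$ is supported on $\mathcal N_{\mathbb R}$, and*
$$\Phi_*\Psi(\mathcal L)\cong R\pi_*(\Phi_*\mathcal L).$$
*In particular, $\Psi(\mathbb C)$ is a direct sum of shifted intersection cohomology complexes of local systems on real nilpotent orbits.*

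*Proof.* By Theorem B, the formula
$$m\big((\xi',Y),t\big)=\big(\Phi^{-1}(t\xi',Y),\,t\big)$$
defines a continuous map $m:V\times[0,1]\to\mathfrak g_{\mathbb R}\times[0,1]$. It is proper because $\pi$ is proper. At $t=0$ it equals $\Phi^{-1}\circ\pi$. Over $t>0$ it equals $j\circ\beta$, where
$$\beta\big((\xi',Y),t\big)=\big(\Phi^{-1}(\xi',Y/t),\,t\big)$$
is a homeomorphism $V\times(0,1]\to\mathcal O\times(0,1]$.

A local system on $V\times(0,1]$ is determined by its restriction to $t=1$. Hence $\beta^*\mathrm{pr}_1^*\mathcal L\cong\mathrm{pr}_1^*\Phi_*\mathcal L$. The derived direct image of this local system in $V\times[0,1]$ is again $\mathrm{pr}_1^*\Phi_*\mathcal L$. Thus
$$Rj_*\mathrm{pr}_1^*\mathcal L\cong Rm_*\mathrm{pr}_1^*\Phi_*\mathcal L,$$
and proper base change at $t=0$ gives the formula.

The last assertion is the decomposition theorem [BBD] for the proper $K$-equivariant map $\pi$ from the smooth variety $V$, transported by $\Phi$. ∎

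On supports, this recovers the known description of limits of elliptic orbits; see [FM, §8].

## References

- [BS] D. Barbasch, M. Sepanski, *Closure ordering and the Kostant–Sekiguchi correspondence*, Proc. Amer. Math. Soc. 126 (1998).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [Bi] R. Bielawski, *Lie groups, Nahm's equations and hyperkähler manifolds*, arXiv:math/0509515.
- [Bq1] O. Biquard, *Sur les équations de Nahm et la structure de Poisson des algèbres de Lie semi-simples complexes*, Math. Ann. 304 (1996).
- [Bq2] O. Biquard, *Twisteurs des orbites coadjointes et métriques hyper-pseudokählériennes*, Bull. Soc. Math. France 126 (1998).
- [Bq3] O. Biquard, *Extended correspondence of Kostant–Sekiguchi–Vergne*, preprint.
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
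- [CN] T.-H. Chen, D. Nadler, *Real and symmetric matrices*, arXiv:2006.10279.
- [CM] D. Collingwood, W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.
- [DKR] A. Dancer, F. Kirwan, M. Röser, *Hyperkähler implosion and Nahm's equations*, arXiv:1411.0545.
- [D] S. Donaldson, *Nahm's equations and the classification of monopoles*, Comm. Math. Phys. 96 (1984).
- [FM] L. Fresse, S. Mehdi, *Approximation of nilpotent orbits for simple Lie groups*, arXiv:2101.08774.
- [Ka] V. Kaimanovich, *Lyapunov exponents, symmetric spaces and a multiplicative ergodic theorem for semisimple Lie groups*, J. Soviet Math. 47 (1989).
- [Ko] A. Kovalev, *Nahm's equations and complex adjoint orbits*, Quart. J. Math. Oxford 47 (1996).
- [Kr1] P. Kronheimer, *Instantons and the geometry of the nilpotent variety*, J. Differential Geom. 32 (1990).
- [Kr2] P. Kronheimer, *A hyper-Kählerian structure on coadjoint orbits of a semisimple complex group*, J. London Math. Soc. 42 (1990).
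- [Ł] S. Łojasiewicz, *Ensembles semi-analytiques*, IHÉS notes, 1965.
- [S] J. Sekiguchi, *Remarks on real nilpotent orbits of a symmetric pair*, J. Math. Soc. Japan 39 (1987).
- [V] M. Vergne, *Instantons et correspondance de Kostant–Sekiguchi*, C. R. Acad. Sci. Paris 320 (1995).
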